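\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\II}{\mathscr{I}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}
\title{\textbf{Forms of Higher Degree over Fraction Fields of Three-dimensional Henselian Domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $K$ be the fraction field of a 3-dimensional excellent henselian local domain whose residue field is algebraically closed of characteristic $0$, for example $K=\mathbb{C}(\!(x,y,z)\!)$. We prove that every nonsingular form of degree $d$ in at least $48d^3$ variables has a nontrivial zero over $K$. Up to the absolute constant this is the bound predicted by Lang's $C_3$ property, and the exponent is best possible. The zero is built from three approximate solutions: a point over the threefold, a line over a surface in it, and a plane over a curve in that surface. To produce them we first show that the analogous 2-dimensional fields are $C_2$, by gluing analytic sections of rationally connected fibrations.
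\end{abstract}

\section{Introduction}\label{sec1}

A field is $C_i$ if every form of degree $d$ in more than $d^i$ variables over it has a nontrivial zero. Let $k$ be an algebraically closed field. By the theorems of Tsen, Lang, Nagata and Greenberg (\cite{La}, \cite{Na}, \cite{Gr}), the fields $k(x_1,\dotsc,x_n)$ and $k(\!(x_1)\!)\cdots(\!(x_n)\!)$ are $C_n$. A question going back to Lang's thesis asks whether the same is true of the field $k(\!(x_1,\dotsc,x_n)\!)=\mathrm{Frac}\,k[\![x_1,\dotsc,x_n]\!]$, which lies between them. For $n\ge 2$ neither classical method applies: power series have no degree to be counted, and an approximate solution cannot be made unimodular by removing a common factor.

Much of the earlier work concerns quadratic forms in dimension 2. Choi--Dai--Lam--Reznick (\cite{CDLR}) treated $k(\!(x,y)\!)$ by Weierstrass preparation, which makes the coefficients of a diagonal form polynomial in one variable. General henselian surfaces were studied by Colliot-Th\'el\`ene--Ojanguren--Parimala (\cite{CTOP}) for separably closed residue fields, by Hu (\cite{Hu}) for finite residue fields, and through patching by Harbater--Hartmann--Krashen (\cite{HHK09}, \cite{HHK13}). These arguments rely on diagonalization, on Galois cohomology or on a transitive group action, and a general form of higher degree offers none of the three.

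\

Our main result concerns forms of every degree in dimension 3.

\begin{thm}\label{thmA}
Let $R$ be an excellent henselian local domain of dimension $3$ whose residue field is algebraically closed of characteristic $0$, and let $K$ be its fraction field.

Then every nonsingular form of degree $d$ in $N\ge 48d^3$ variables over $K$ has a nontrivial zero.
\end{thm}

The exponent is optimal, since the nonsingular form $\sum_{0\le a,b,c<d}x^ay^bz^c\,T_{abc}^d$ in $d^3$ variables is anisotropic over $k(\!(x,y,z)\!)$. By restriction to a general linear subspace, the theorem also applies to any form whose singular locus has codimension $\ge 48d^3$ in affine space. It falls short of the $C_3$ property in two respects: the constant 48 is presumably superfluous, and forms with a larger singular locus are not covered.

The proof needs zeros of highly singular systems in dimension 2. We therefore prove the following statement on the way. (Remark \ref{remFinal} shows that it cannot be avoided.)

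\begin{thm}\label{thmB}
The fraction field of a $2$-dimensional excellent henselian local domain with algebraically closed residue field of characteristic $0$ is $C_2$.
\end{thm}

In both dimensions, Weierstrass division replaces the given form by one that is polynomial in one variable and congruent to it modulo a high power of a discriminant $\delta$. The new form has a zero. Hensel's lemma does not carry this zero back, because we have no control over the ideal generated by its coordinates. We change the zero along a subvariety instead. In dimension 2 this is done with rational curves, and the outcome is as follows.

\begin{thm}\label{thmC}
Let $k$ be algebraically closed of characteristic $0$. Let $Y\subseteq\Aff^m_k\times\PP^n_k$ be a closed subscheme which is smooth, with rationally connected fibers, over the locus where a polynomial $\Delta\in k[z_1,\dotsc,z_m]$ does not vanish. There is an integer $M$ with the following property.

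Let $a,a'\in k[\![x,y]\!]^m$. Suppose that $\delta=\Delta(a)$ is a nonzero nonunit and that $a'\equiv a\pmod{\delta^M}$. If $Y_{a'}$ has a point over $k(\!(x,y)\!)$, then so has $Y_a$.
\end{thm}

In dimension 3 rational surfaces are needed as well. To find a plane in a hypersurface over a $C_3$ field takes about $d^5$ variables. The main idea of the paper is that a line is needed only over a divisor, and a plane only over a curve. Each extra parameter is then offset by a drop in the dimension of the base, and the cost stays of order $d^3$.

Several ideas are borrowed. The gluing is a non-archimedean form of the smoothing of combs (\cite{Ko96}, \cite{GHS}), carried out by a Cartan type argument as in \cite{HHK09}, and it rests on Koll\'ar's theorem on very free curves over large fields (\cite{Ko99}). The argument of $\S$\ref{sec3p2} is modeled on the converse theorem of Graber--Harris--Mazur--Starr (\cite{GHMS}). The use of rational surfaces over a base of higher dimension is in the spirit of de Jong--He--Starr (\cite{dJHS}).

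\

Section \ref{sec2} collects standard facts. Theorems \ref{thmC} and \ref{thmB} are proved in section \ref{sec3}, and Theorem \ref{thmA} in section \ref{sec4}, which uses nothing from section \ref{sec3} except Theorem \ref{thmB}. The following conventions hold throughout.

\

$\bullet$ $k$ is an algebraically closed field of characteristic $0$.

$\bullet$ Rationally connected varieties are geometrically integral. A morphism $\phi:\PP^1\to Y$ to a smooth variety is \emph{very free} if $\phi^*T_Y$ is ample.

$\bullet$ Absolute values are non-archimedean. The absolute value of a vector is the largest absolute value of a coordinate. For points of projective space we put $\dist(p,p')=\max|p_ip'_j-p_jp'_i|/(|p|\,|p'|)$, which is an ultrametric.

\section{Some preliminaries}\label{sec2}

\subsection{$C_i$ fields and Newton's method}\label{sec2p1}

An extension of transcendence degree $j$ of a $C_i$ field is $C_{i+j}$ (\cite{La}, \cite{Na}). Suppose that a $C_i$ field has a valuation with value group isomorphic to $\mathbb{Z}^i$. It then has an anisotropic diagonal form of degree $d$ in $d^i$ variables for every $d$. Hence, by \cite[Thm.~4]{La}, forms of degrees $d_1,\dotsc,d_r$ in more than $\sum d_j^i$ variables have a common nontrivial zero over it.

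The completion of an excellent henselian local domain is a domain. By Artin approximation (\cite{Po}), a form that has a nontrivial zero over the completion has one over the ring itself. It thus suffices to prove Theorems \ref{thmA} and \ref{thmB} for complete rings.

\begin{lemma}\label{newton}
Let $A$ be a ring, $\delta\in A$, and $P:E\to E'$ a polynomial map between $\delta$-adically complete $A$-modules. Assume that $\delta^cE'\subseteq dP_0(E)+\delta^{c+1}E'$ and that $P(0)\in\delta^bE'$ with $b>2c$. Then $P$ has a zero in $\delta^{b-c}E$.
\end{lemma}
\begin{proof}
Suppose $w\in\delta^{b-c}E$ and $P(w)\in\delta^jE'$ with $j\ge b$. As $dP_w\equiv dP_0\pmod{\delta^{c+1}}$, there is $w'\in\delta^{j-c}E$ with $P(w)+dP_w(w')\in\delta^{j+1}E'$. Since $2(j-c)>j$, we get $P(w+w')\in\delta^{j+1}E'$. Now iterate.
\end{proof}

\subsection{Tate rings}\label{sec2p2}

Let $S=S^\circ[1/\delta]$, where $S^\circ$ is a $\delta$-adically complete noetherian ring. Let $\MM(S)$ be the compact space of multiplicative seminorms on $S$ that are $\le1$ on $S^\circ$ and satisfy $|\delta|=1/2$. A point $\nu$ has a completed residue field $H(\nu)$. We use the following facts.

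\medskip

(T1) An element that vanishes nowhere on $\MM(S)$ is a unit. An element of absolute value $<1$ everywhere is topologically nilpotent (\cite[Chap.~1]{Be}). So finitely many elements of the latter kind lie in a $\delta$-adically complete subring on which all the seminorms are $\le1$.

(T2) A rational subset $U\subseteq\MM(S)$ has a ring of functions $\OO(U)$ of the same type as $S$. Tate's acyclicity theorem holds (\cite[Thm.~2.2]{Hub}) and vector bundles can be glued (\cite[Thm.~2.7.7]{KL}). Hence so can sections of a projective $S$-scheme.

(T3) If $Z$ is smooth over $S$, any point of $Z(H(\nu))$ can be approximated by values at $\nu$ of sections of $Z$ defined near $\nu$. To see this, approximate its coordinates in a standard smooth chart and apply Newton's method on a neighborhood of $\nu$.

(T4) For a tuple of variables $\alpha$, let $S\{\alpha\}=\varinjlim_l S\langle\alpha/\delta^l\rangle$ be the ring of convergent power series. By Newton's method it is henselian along $(\alpha)$. So if $J\subseteq(\alpha)$ is an ideal, sections modulo $J$ of a smooth quasi-projective $S\{\alpha\}$-scheme lift. This is \cite{El} in the affine case, to which one reduces by Jouanolou's trick.

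\section{Forms over local henselian surfaces}\label{sec3}

\subsection{Gluing along very free curves}\label{sec3p1}

In this subsection we keep the notation of Theorem \ref{thmC}.

\begin{lemma}\label{uniform}
There are integers $c$ and $M\ge2$ such that the following holds for every complete valued field $H\supseteq k$ with $k\subseteq\mathcal{O}_H$, and every $a\in\mathcal{O}_H^m$ such that $\delta=\Delta(a)$ satisfies $0<|\delta|<1$.

$(\mathrm{i})$ If $p,p'\in Y_a(H)$ and $\dist(p,p')<|\delta|^c$, there is a very free $H$-morphism $\phi:\PP^1\to Y_a$ with $\phi(0)=p$ and $\phi(\infty)=p'$.

$(\mathrm{ii})$ If $|a'-a|\le|\delta|^M$, every point of $Y_{a'}(H)$ is at distance $<|\delta|^c$ from a point of $Y_a(H)$.
\end{lemma}
\begin{proof}
Suppose (i) fails for every $c$, and take an ultraproduct of counterexamples. Let $\mathcal{O}^*$ be its valuation ring and put $\mathfrak{n}=\bigcap_j\delta^j\mathcal{O}^*$. Then $\mathcal{O}=\mathcal{O}^*[1/\delta]$ is a henselian valuation ring with maximal ideal $\mathfrak{n}$, and $Y_a$ is smooth and projective over $\mathcal{O}$. The residue field of $\mathcal{O}$ carries the nontrivial henselian valuation ring $\mathcal{O}^*/\mathfrak{n}$, so it is a large field. The points $p,p'$ have the same reduction $\bar p$.

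Over a large field, every rational point of a smooth proper separably rationally connected variety is the image of a rational point under a very free morphism from $\PP^1$ (\cite[Thm.~1.4 and Remark 1.10]{Ko99}). After composing with a double cover of $\PP^1$, we get a very free curve sending both $0$ and $\infty$ to $\bar p$. Evaluation at $0,\infty$ is a smooth morphism from the scheme of very free curves to $Y_a\times Y_a$. So the curve lifts to a very free curve over $\mathcal{O}$ joining $p$ to $p'$. This contradicts \L o\'s's theorem.

Now fix $c$ and suppose (ii) fails for every $M$. In the ultraproduct $a'\equiv a\pmod{\mathfrak{n}}$, so the reduction of the given point lifts to $Y_a(\mathcal{O})$. This is again a contradiction.
\end{proof}

Put $A=k[\![x,y]\!]$ and $\MM=\MM(A[1/\delta])$. The scheme $Y_a$ is smooth and projective over $A[1/\delta]$.

\begin{lemma}\label{glue}
Let $U\subseteq\MM$ be a rational subset, $g\in A$, and $r_-<r_+$ elements of $2^{\mathbb{Q}}$. Let $U_-,U_0,U_+$ be the parts of $U$ where $|g|\le r_-$, where $r_-\le|g|\le r_+$ and where $|g|\ge r_+$. Let $s_\pm$ be sections of $Y_a$ over $U_\pm\cup U_0$. Suppose that over $U_0$ there is a family $\phi$ of very free curves with $\phi(0)=s_-$ and $\phi(\infty)=s_+$.

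Then $Y_a$ has sections over $U$ that are arbitrarily close to $s_-$ on $U_-$ and to $s_+$ on $U_+$.
\end{lemma}
\begin{proof}
Over $\OO(U_\pm\cup U_0)$ there is an affine scheme $V_\pm$, \'etale over some $\Aff^l$ and smooth over $Y_a$, with a section lying above both $0$ and $s_\pm$. Indeed, lift $s_\pm$ to an affine Jouanolou bundle over $Y_a$. Multiply by a vector bundle on the base so that the conormal module of the section becomes free, lift a basis of this module to functions, and shrink. Inverting the \'etale map by (T4) gives a convergent family of sections $e_\pm(\alpha)$ of $Y_a$ with $e_\pm(0)=s_\pm$.

By (T4), $\phi$ extends to a family $\phi_{\alpha,\beta}$ over $\OO(U_0)\{\alpha,\beta\}$ whose values at $0$ and $\infty$ are $e_-(\alpha)$ and $e_+(\beta)$. Lifting to $V_\pm$, again by (T4), we find convergent series $h_\pm(\alpha,\beta,u)$ such that
\[
\phi_{\alpha,\beta}(u)=e_-(\alpha+uh_-),\qquad \phi_{\alpha,\beta}(1/u)=e_+(\beta+uh_+).
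\]
Put $C_\pm=U_\pm\cap U_0$. Choose a unit $t=g^i\delta^j$ on $U_0$ with $|t|<1$ on $C_-$ and $|t|>1$ on $C_+$. For a large integer $q$, we look for small $\alpha,\beta\in\OO(U_0)^l$ and $w_\pm\in\OO(U_\pm)^l$ such that
\[
w_--\alpha=t^qh_-(\alpha,\beta,t^q)\ \text{ on }C_-,\qquad w_+-\beta=t^{-q}h_+(\alpha,\beta,t^{-q})\ \text{ on }C_+.
\]
The left hand sides define a linear map that is independent of $q$. It is surjective by (T2), hence open. On a fixed small ball, the right hand sides and their Lipschitz constants tend to $0$ as $q\to\infty$. So successive approximation gives a solution for large $q$, and this solution tends to $0$. The sections $e_-(w_-)$, $\phi_{\alpha,\beta}(t^q)$ and $e_+(w_+)$ over $U_-$, $U_0$ and $U_+$ agree on the overlaps, and they glue by (T2).
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thmC}$]
Take $c,M$ as in Lemma \ref{uniform}. The given point extends to a section $v$ of $Y_{a'}$ over the Dedekind ring $A[1/\delta]$. Call a local section $s$ of $Y_a$ \emph{close at} $\nu$ if $\dist(s(\nu),v(\nu))<|\delta|^c$. By Lemma \ref{uniform} (ii) and (T3), $\MM$ is covered by open sets carrying a section that is close everywhere.

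The topology of the compact space $\MM$ is defined by the functions $|g|$, $g\in A$. So there are nonzero $g_1,\dotsc,g_l\in A$ (repetitions allowed) and positive numbers $r_1,\dotsc,r_l$ such that every cell of level $l$ lies in a member of the covering. Here a \emph{cell of level} $j$ is a closed set defined by one of the two conditions $|g_i|\le r_i$, $|g_i|\ge r_i$ for each $i\le j$. We may choose the $r_i$ so that $2,r_1,\dotsc,r_l$ are multiplicatively independent.

The sets $W_i=\{|g_i|=r_i\}$ are then finite and pairwise disjoint. Indeed, a seminorm with nonzero kernel has a discrete value group, and any other has a value group of rational rank $\le2$. This gives disjointness. Next take a regular model of $\Spec A$ on which $g_i\delta$ has simple normal crossings. A point of $W_i$ is centered at one of the finitely many crossings, and the values of $g_i$ and $\delta$ determine the values of the two local parameters there. These are multiplicatively independent, so they determine the seminorm.

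We show by descending induction on $j$ that, near every cell $\Omega$ of level $j$, there is a section that is close at all points of $\Omega\cap(W_1\cup\dots\cup W_j)$. This holds for $j=l$. Let $\Omega$ have level $j-1$, and let $s_\pm$ be the sections already found near its two halves. At each of the finitely many points of $\Omega\cap W_j$, they are joined by a very free curve (Lemma \ref{uniform} (i)). By (T3) they are joined by a family of very free curves over a neighborhood of this finite set. By compactness, Lemma \ref{glue} applies to $g=g_j$, a small rational neighborhood $U$ of $\Omega$, and numbers $r_-<r_j<r_+$ near $r_j$. We may assume that $U_0$ misses $W_1,\dotsc,W_{j-1}$, and then the glued section has the required property. For $j=0$ we obtain a point of $Y_a(A[1/\delta])$.
\end{proof}

\subsection{A rationally connected subfamily}\label{sec3p2}

A singular hypersurface of low degree need not be rationally connected. We have to find a single rationally connected subvariety which receives the solutions of all the approximate problems.

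Let $X\subseteq\PP^m\times\PP^n$ be a closed subset over $k$, with $m\ge1$. A \emph{test of bidegree} $(h_1,h_2)$ is a nonzero $(m+1)$-tuple $\varphi$ of polynomials in $s,t$, of degree $\le h_1$ in $s$ and $\le h_2$ in $t$, over an algebraically closed extension of $k$. It is \emph{generic} if its coefficients are algebraically independent over $k$. A \emph{lift} of $\varphi$ of bidegree $(e_1,e_2)$ is a nonzero $(n+1)$-tuple $v$, with the analogous degree bounds, such that $(\varphi,v)$ is a point of $X$ over the field of rational functions in $s,t$. The \emph{locus} of the lift is the closure of this point over $k$. The tests that have a lift of a given bidegree form a closed cone. So if a generic test has such a lift, all tests do.

\begin{defn}
We say that $X$ has \emph{property} (L) if there is a constant $C$ such that, for all $h_1,h_2\ge1$, every test of bidegree $(h_1,h_2)$ has a lift of bidegree $(Ch_1,Ch_2)$.
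\end{defn}

\begin{lemma}\label{degen}
$(\mathrm{i})$ Suppose that a generic test of bidegree $(h_1,2h_2)$ has a lift of bidegree $(e_1,e_2)$. Then a generic test of bidegree $(h_1,h_2)$ has a lift of bidegree $(e_1,e_2/2)$ whose locus is contained in that of the given lift. The same holds with $s$ and $t$ exchanged.

$(\mathrm{ii})$ Suppose that the tests of bidegree $(h,h)$ with a lift of bidegree $(e,e)$ contain a subvariety of codimension $\le r$. If $h\ge(2r+1)h_2$, then all tests of bidegree $(h,h_2)$ have a lift of bidegree $(e,e)$.
\end{lemma}
\begin{proof}
Let $\omega$ be the convex function with $\omega(0)=0$ and slope $i$ on $[(i-1)h_2,ih_2]$. Adjoin an indeterminate $\epsilon$ and write a test as $\varphi=\sum_j\epsilon^{\omega(j)}\psi_j(s)t^j$. Consider a valuation, trivial on $k$ and positive on $\epsilon$, for which all the $\psi_j$ are integral. Substitute $\epsilon^{-i}t$ for $t$, rescale, reduce, and remove a power of $t$. Then $\varphi$ becomes the \emph{$i$-th block}, which is the polynomial with coefficients $\bar\psi_j$, $(i-1)h_2\le j\le ih_2$. If this block is nonzero, a lift $v$ of $\varphi$ becomes a lift $v_i$ of the block, whose locus is contained in that of $v$. The degree of $v_i$ in $t$ is the length of the segment of slope $i$ of the Newton polygon of $v$. Hence $\sum_i\deg_tv_i\le\deg_tv$, while the degree in $s$ does not increase.

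For (i), use an extension of the Gauss valuation in the coefficients of the $\psi_j$. Both blocks are generic, and one of $v_1,v_2$ has degree $\le e_2/2$ in $t$.

For (ii), we may assume that the subvariety is a cone. In the coordinates $\psi$ it is a cone over $k(\epsilon)$, and its flat limit at $\epsilon=0$ has the same codimension. Take its generic point, with a valuation centered at the generic point of a component of the limit. The blocks numbered $1,3,\dotsc,2r+1$ involve disjoint sets of coefficients, so one of them is generic.
\end{proof}

By (i), in order to verify (L) it is enough to treat the bidegrees $(2^j,2^j)$ for infinitely many $j$.

\begin{prop}\label{core}
If $X$ has property $(\mathrm{L})$, there is a smooth projective variety $\tilde X$ with a morphism to $X$, such that $\tilde X$ has property $(\mathrm{L})$ and the generic fiber of $\tilde X\to\PP^m$ is rationally connected.
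\end{prop}
\begin{proof}
We may assume that no proper closed subset of $X$ has property (L).

\emph{Step $1$: generic lifts.} For each $l$, choose a lift of bidegree $(C2^l,C2^l)$ of a generic test of bidegree $(2^l,2^l)$. By Lemma \ref{degen} (i) we obtain, for all $j\le l$, lifts $v_j^l$ of bidegree $(C2^j,C2^j)$ of generic tests of bidegree $(2^j,2^j)$, whose loci increase with $j$. For fixed $j$ the degrees are bounded. So the ultraproduct over $l$, along a fixed nonprincipal ultrafilter, is a lift $v_j$ of a generic test with the same bounds. By \L o\'s's theorem the loci of the $v_j$ increase with $j$. Being irreducible, they stabilize, and the limit has property (L). Thus $X$ is irreducible and is the locus of $v_j$ for all large $j$.

Take a resolution $\tilde X\subseteq\PP^m\times\PP^{n'}$ of $X$ on which the relative maximal rationally connected fibration is a morphism
\[
\tilde X\longrightarrow Z\longrightarrow\PP^m,\qquad Z\subseteq\PP^m\times\PP^{n''}.
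\]
The generic fiber of $\tilde X\to Z$ is rationally connected, and the generic point of $Z$ lies on no rational curve contracted in $\PP^m$ (\cite[IV.5]{Ko96}, \cite{GHS}). We must show that $Z\to\PP^m$ is birational. Put $r=\dim Z-m$.

Fix a large $h=2^j$. Since $v_j$ has locus $X$, it lifts to $\tilde X$. We thus have a generic test $\varphi$ of bidegree $(h,h)$ and a lift with locus $\tilde X$. This lift and its image $\zeta$ in $Z$ have bidegree $(C'h,C'h)$, where $C'$ is independent of $h$.

\emph{Step $2$: the value of $\zeta$ at a point is determined by that of $\varphi$.} Let $s_1,t_1,\dotsc,s_{r+2},t_{r+2}$ be new indeterminates. Let $G_i$ be the union of the lines $s=s_a$ and $t=t_a$ for $a\le i$, and let $p=\zeta(s_1,t_1)$. At each crossing of this grid the value of $\zeta$ is a generic point of $Z$ over $k$. By bend and break, a positive dimensional family of sections over a curve, all passing through one point, produces a vertical rational curve through that point (\cite[$\S$3]{GHMS}). Consequently:

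\medskip
$(*)$ \emph{On a line $\Lambda$ of the grid, $\zeta|_\Lambda$ is algebraic over $\varphi|_\Lambda$, the coordinates of any one crossing on $\Lambda$, and the value of $\zeta$ at that crossing.}
\medskip

Let $k_i$ be generated over $k$ by the $s_a,t_a$ with $a\le i$ and by $\varphi|_{G_i}$. The transcendence degree of $p$ over $k_i$ is at most $r$ and does not increase with $i$. Choose $i\le r+1$ such that it is the same for $i$ and $i+1$. Let $\Omega$ be the algebraic closure of $k_i(p)$. By $(*)$, $\zeta|_{G_i}$ is defined over $\Omega$. Write
\[
\varphi=\varphi_0+P\psi,\qquad P=\prod_{a\le i}(s-s_a)(t-t_a),
\]
where $\varphi_0$ is defined over $k_i$ and $\psi$ has bidegree $(h-i,h-i)$. Over $\Omega$, $\psi$ is the generic point of a subvariety $\Pi$ of codimension $\le r$ in the space of such tests.

Put $\xi=(s_{i+1},t_{i+1})$. By the choice of $i$, the restrictions of $\psi$ to the two grid lines through $\xi$ are generic over $\Omega(\xi)$, subject only to agreeing at $\xi$. So they are algebraically independent over $\Omega(\xi,\varphi(\xi))$. Both lines meet $G_i$. Hence, by $(*)$, $\zeta(\xi)$ becomes algebraic when either restriction is adjoined to this field. It follows that
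\begin{equation}\label{alg}
\zeta(\xi)\text{ is algebraic over }\Omega(\xi,\varphi(\xi)).
\end{equation}
The same then holds for every point $\xi$ that is generic over $\Omega$ and the coefficients of $\varphi$ and its lift.

\emph{Step $3$: removing the dependence on $\xi$.} Let $\xi_0$ be a pair of new indeterminates, $\Omega'$ the algebraic closure of $\Omega(\xi_0)$, and $\epsilon$ another indeterminate. Put $\chi(\eta)=\epsilon\,\psi(\xi_0+\epsilon\eta)$, where $\eta$ is a pair of variables. In the coordinates $\chi$, the variety $\Pi$ over $\Omega'(\epsilon)$ has a flat limit which contains $0$, and so has codimension $\le r$. Choose a valuation, trivial on $\Omega'$, centered at the generic point $\bar\chi$ of a component of this limit. Extend it to the coefficients of the lift, and by the Gauss rule to $\eta$.

Take $\xi=\xi_0+\epsilon\eta$. Then $\epsilon\varphi(\xi)$ reduces to $P(\xi_0)\bar\chi(\eta)\ne0$, so our lift specializes to a lift of $\bar\chi$. The field $\Omega(\xi,\varphi(\xi))$ has transcendence degree $\le m+3$ over $\Omega$, and the valuation is nontrivial on it. Its residue field therefore has transcendence degree $\le m+2$ over $\Omega$, and it contains $\xi_0$. By \eqref{alg}, the specialization of $\zeta$ lies in an irreducible subvariety $T\subseteq Z_{\Omega'}$ of dimension $\le m$.

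Fix a power $q$ of 2 with $q\ge4r+2$. Apply Lemma \ref{degen} (ii), over $\Omega'$, to the inverse image of $T$ in $\tilde X$. All tests of bidegree $(h/q,h/q)$ lift to it, with bidegree $(C'h,C'h)$. In particular a general line of $\PP^m$ lifts to $T$. By Bertini's irreducibility theorem, $T\to\PP^m$ is birational. So $T$ is the graph of a tuple $\sigma$ of coprime forms of some degree $e$. The lift to $T$ of a general rational curve of degree $h/q$ has degree $eh/q$. Hence $e\le e_0$, for an integer $e_0$ independent of $h$.

\emph{Step $4$: conclusion.} For a nonzero $(n''+1)$-tuple $\sigma$ of forms of degree $e_0$, let $\tilde X_\sigma$ be the inverse image of the closed set $\{(b,z)\in Z:\ z\wedge\sigma(b)=0\}$. Let $\Sigma_l$ be the set of those $\sigma$, up to scalars, such that for all $j\le l$ every test of bidegree $(2^j,2^j)$ has a lift to $\tilde X_\sigma$ of bidegree $(qC'2^j,qC'2^j)$. The $\Sigma_l$ form a decreasing sequence of closed subsets of a projective space over $k$. They are nonempty by Step 3 and Lemma \ref{degen} (i). So they have a common $k$-point $\sigma$, and $\tilde X_\sigma$ has property (L). Its image in $X$ has property (L) as well. By minimality $\tilde X_\sigma=\tilde X$, which means that $Z$ is the graph of $\sigma$.
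\end{proof}

\subsection{The $C_2$ property}\label{sec3p3}

\begin{proof}[Proof of Theorem $\ref{thmB}$]
By $\S$\ref{sec2p1} and Cohen's structure theorem, we may assume that the field is $K=k(\!(x,y)\!)$. Let $f$ be a form of degree $d$ in $N>d^2$ variables over $K$. Its coefficients lie in a subfield $E$ of some finite degree $r$ over $k(a_1,\dotsc,a_m)$, where $m\ge1$ and the $a_i\in k[\![x,y]\!]$ are algebraically independent nonunits. Expanding in a basis of $E$ turns $f$ into $r$ forms of degree $d$ in $rN$ variables. After clearing denominators and homogenizing in the $a_i$, to some degree $D$, they define a closed subset $X\subseteq\PP^m\times\PP^{rN-1}$.

A lift of bidegree $(Ch_1,Ch_2)$ involves $rN\prod_i(Ch_i+1)$ unknowns, subject to at most $r\prod_i(dCh_i+Dh_i+1)$ homogeneous equations. So $X$ has property (L), with any integer $C$ such that $N>(d+D/C)^2$. Let $\tilde X$ be given by Proposition \ref{core} and let $Y$ be its restriction to $\Aff^m$. Choose $\Delta\neq0$, divisible by $z_1$, and $M$ as in Theorem \ref{thmC}. Put $\delta=\Delta(a)$.

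After a linear change of the coordinates $x,y$, Weierstrass division gives $a'\in k[\![x]\!][y]^m$ with $a'\equiv a\pmod{\delta^M}$. By (L), the truncation of $(1,a')$ modulo any power of $x$ has a lift to $\tilde X$ which is not divisible by $x$ and whose degree in $y$ is bounded independently of that power. By Greenberg's theorem (\cite{Gr}), $Y_{a'}$ has a point over $k(\!(x)\!)(y)\subseteq K$. Theorem \ref{thmC} now gives $Y_a(K)\ne\emptyset$. As $K$ is a large field, $Y_a(K)$ is Zariski dense in $Y_a$.

A geometric point of the generic fiber of $X$ consists of $r$ vectors, one for each embedding of $E$, not all zero. The Galois group permutes the embeddings transitively and the generic fiber of $Y$ is geometrically integral. So none of these vectors vanishes identically on $Y_a$. At a general $K$-point, the vector attached to the given embedding $E\subseteq K$ is a nontrivial zero of $f$.
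\end{proof}

\section{Forms over local henselian threefolds}\label{sec4}

Let $R$ and $K$ be as in Theorem \ref{thmA}, with residue field $k$. We may assume that $R$ is complete and normal, and we fix a coefficient field $k\subseteq R$. Let $f$ be a nonsingular form of degree $d\ge2$ in $N\ge48d^3$ variables, with coefficients in $R$.

The letter $\sigma$ will now denote a nonempty subset of $\{1,2,3\}$. The \emph{support} of $\gamma\in\mathbb{N}^3$ is the set of $\alpha$ with $\gamma_\alpha>0$.

\begin{defn}
An $N$-tuple $\Phi$ of cubic forms in the variables $(t_\alpha)_{\alpha\in\sigma}$ over an $R$-algebra $S$ is called \emph{spanning} if the forms $\partial_if(\Phi)$ generate the $S$-module of all forms of degree $3d-3$ in these variables.
\end{defn}

\subsection{Gluing along a triangle}\label{sec4p1}

Let $\delta\in R$ be a nonzero nonunit. Let $\cS=\bigoplus_{j\ge0}\cS_j$ be a graded domain containing $R$, which is finite over $R[\tau_1,\tau_2,\tau_3]$ for some nonzero $\tau_\alpha\in\cS_1$. Put $\tau_\sigma=\prod_{\alpha\in\sigma}\tau_\alpha$. Let $S_\sigma^\circ$ be the $\delta$-adic completion of $\cS[1/\tau_\sigma]_0$, and put $S_\sigma=S_\sigma^\circ[1/\delta]$.

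\begin{prop}\label{triangle}
For each $\gamma\in\mathbb{N}^3$ of sum $3$, let $\Phi_\gamma\in S_{\mathrm{supp}\,\gamma}^N$. Suppose that, for every $\sigma$, the tuple
\[
\Phi_\sigma=\sum_{\mathrm{supp}\,\gamma\subseteq\sigma}\Phi_\gamma t^\gamma
\]
over $S_\sigma$ is spanning and satisfies $f(\Phi_\sigma)=0$. Then $f$ has a nontrivial zero in $\cS_{3q}^N$ for all large $q$.
\end{prop}
\begin{proof}
After multiplying by a power of $\delta$, we may assume that the $\Phi_\gamma$ have entries in the rings $S_\sigma^\circ$. There is $c\ge1$ such that, for every $\sigma$ and every monomial $t^\beta$ of degree $3d-3$ supported in $\sigma$, we have an identity
\begin{equation}\label{span}
\delta^ct^\beta=\sum_ia_i\,\partial_if(\Phi_\sigma),\qquad a_i\in S_\sigma^\circ.
\end{equation}
Put $b=6c+1$. Approximate the $\Phi_\gamma$ and the $a_i$ modulo $\delta^b$ by elements of the uncompleted rings. From now on the equations $f(\Phi_\sigma)=0$ and \eqref{span} hold modulo $\delta^b$ only. Write $\Phi$ for $\Phi_{\{1,2,3\}}$. The coefficient of $t^\beta$ in $f(\Phi)$ or in $\partial_if(\Phi)$ lies in $\cS[1/\tau_{\mathrm{supp}\,\beta}]$.

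Choose $\kappa\ge1$ such that $\cS$ is generated as an $R[\tau_1,\tau_2,\tau_3]$-module in degrees $\le\kappa$. We also require that the appropriate $\tau_\sigma^\kappa$ clears the denominator of each of the finitely many elements just mentioned, and of each error term divided by $\delta^b$. For $q>10\kappa$ put
\[
E=\cS_{3q}^N,\qquad E'=\cS_{3dq},\qquad v=\Phi(\tau_1^q,\tau_2^q,\tau_3^q)\in E.
\]
Then $f(v)\in\delta^bE'$. Put $J=df_v(E)+\delta^bE'$. For $\sigma$ of cardinality $j$, let $E'_\sigma=E'\cap\tau_\sigma^{(4-j)\kappa}\cS$. We claim that
\begin{equation}\label{filtr}
\delta^cE'_\sigma\subseteq J+\sum_{\alpha\notin\sigma}E'_{\sigma\cup\{\alpha\}}.
\end{equation}

The $R$-module $E'_\sigma$ is generated by elements $\mu=\tau^\rho h$, with $h$ homogeneous of degree $\le\kappa$ and $\rho_\alpha\ge(4-j)\kappa$ for $\alpha\in\sigma$. If $\rho_\alpha\ge3\kappa$ for some $\alpha\notin\sigma$, then $\mu\in E'_{\sigma\cup\{\alpha\}}$. Otherwise
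\[
\sum_{\alpha\in\sigma}\Big\lfloor\frac{\rho_\alpha-(4-j)\kappa}{q}\Big\rfloor>\frac{3dq-10\kappa}{q}-3>3d-4.
\]
So we can write $\mu=\tau^{q\beta}\mu'$, where $\beta$ is supported in $\sigma$ and has sum $3d-3$, and where $\mu'\in\cS_{3q}$ is divisible by $\tau_\sigma^{(4-j)\kappa}$. With $a_i$ as in \eqref{span}, the vector $w=(\mu'a_i)$ lies in $E$ and is divisible by $\tau_\sigma^{(3-j)\kappa}$. In $df_v(w)=\sum w_i\partial_if(v)$, the monomials of $\partial_if(\Phi)$ supported in $\sigma$ contribute $\delta^c\mu$ modulo $\delta^bE'$. Any other monomial involves some $t_\alpha$ with $\alpha\notin\sigma$, and its contribution to $\partial_if(v)$ lies in $\tau_\alpha^{3\kappa}\cS$. Its contribution to $df_v(w)$ therefore lies in $E'_{\sigma\cup\{\alpha\}}$. This proves \eqref{filtr}.

Since $E'=E'_{\{1\}}+E'_{\{2\}}+E'_{\{3\}}$, three applications of \eqref{filtr} give $\delta^{3c}E'\subseteq J$. By Lemma \ref{newton}, $f$ has a zero $v'\equiv v\pmod{\delta^{3c+1}}$. We have $\delta^{3c}E'\subseteq df_{v'}(E)+\delta^{3c+1}E'$, so $df_{v'}\neq0$ and $v'\ne0$.
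\end{proof}

\subsection{A supply of spanning cubic maps}\label{sec4p2}

Put $e=3d$ and
\begin{equation}\label{ni}
n_1=e^3+1,\qquad n_2=\sum_{j=1}^ej^2+1,\qquad n_3=\sum_{j=1}^ej(e-j+1)+1.
\end{equation}
Let $\rho=\binom{e-1}{2}$ be the dimension of the space of ternary forms of degree $3d-3$. Since $e\ge6$,
\begin{equation}\label{count}
\rho+(n_1+n_2+n_3-3)=\tfrac32e^3+\tfrac32e^2-e+1\le\tfrac74e^3\le N.
\end{equation}

\begin{lemma}\label{cubic}
There is a homogeneous cubic map $G:k^{n_1}\oplus k^{n_2}\oplus k^{n_3}\to k^N$ such that $G(t_1u_1,t_2u_2,t_3u_3)$ is spanning for all nonzero $u_\alpha\in\overline{K}^{n_\alpha}$.
\end{lemma}
\begin{proof}
We work over $\overline K$, in the space of $N$-tuples $\Phi$ of ternary cubics. For a nonzero linear functional $\theta$ on forms of degree $3d-3$, consider the cone defined by $\theta(\partial_if(\Phi))=0$ for all $i$. Its dimension is an upper semicontinuous, $\mathrm{GL}_3$-invariant function of $[\theta]\in\PP^{\rho-1}$. This function is therefore largest on the unique closed orbit, which consists of the evaluations at points of $\PP^2$. For evaluation at a point, the equations say that $\Phi$ vanishes there, because $f$ is nonsingular. So the cone has codimension $\ge N$ for every $\theta$, and the non-spanning $\Phi$ have codimension $\ge N-\rho+1$.

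For fixed nonzero $u_1,u_2,u_3$, the linear map $G\mapsto G(t_1u_1,t_2u_2,t_3u_3)$ is surjective. By \eqref{count}, $N-\rho+1$ exceeds the dimension of $\prod\PP^{n_\alpha-1}$. Hence a general $G$ has the required property, and it can be chosen over $k$.
\end{proof}

Fix such a $G$. Write $\Psi_\sigma(u)$ for $G(t_1u_1,t_2u_2,t_3u_3)$ with $t_\alpha=0$ for $\alpha\notin\sigma$. By properness there is a nonzero nonunit $\delta\in R$ such that the conclusion of the lemma holds at all geometric points of $\Spec R[1/\delta]$. The Nullstellensatz then gives a constant $C_0$ with the following property. For any $\sigma$, any monomial $t^\beta$ of degree $3d-3$ supported in $\sigma$, and any linear forms $m_\alpha$ over $k$, there is an identity
\begin{equation}\label{null}
\Big(\delta\prod_{\alpha\in\sigma}m_\alpha(u_\alpha)\Big)^{C_0}t^\beta=\sum_ia_i(u)\,\partial_if(\Psi_\sigma(u)).
\end{equation}
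Here the $a_i$ are polynomials over $R$ in the $u_\alpha$, $\alpha\in\sigma$, of degree bounded independently of the $m_\alpha$.

We are free to replace $\delta$ by a multiple. Write $R$ as a finite extension of $R_0=k[\![x_1,x_2,x_3]\!]$. Let $\vartheta\in R$ be a primitive element for the extension of fraction fields, with minimal polynomial $\Theta$. We may assume that $f$ was scaled to have coefficients in $R_0[\vartheta]$, that $\delta$ lies in $R_0$ and is divisible by the discriminant of $\Theta$, and that $\delta$ is regular in $x_3$. The data $f,G,\delta$ are now fixed.

\begin{lemma}\label{approx}
For every $M\ge2$, there are a form $f'\equiv f\pmod{\delta^M}$ over $R$ and a nonzero $u_1\in R^{n_1}$ with $f'(G(u_1,0,0))=0$.
\end{lemma}
\begin{proof}
By Weierstrass division, every element of $R_0$ is congruent modulo $\delta^{M+1}$ to an element of $k[\![x_1,x_2]\!][x_3]$. Approximate $\Theta$ in this way. By Lemma \ref{newton} the new polynomial has a root $\vartheta'\equiv\vartheta\pmod{\delta^M}$ in $R$. So we can choose $f'$ with coefficients in $k(\!(x_1,x_2)\!)(x_3,\vartheta')$. This field is $C_3$ by Theorem \ref{thmB}, and $n_1>e^3$.
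\end{proof}

\subsection{A flag of approximate solutions}\label{sec4p3}

The essential point of the next proposition is that the exponents do not depend on the solution $u_1$, however complicated it may be. For vectors $w_\alpha$ and $\beta\in\mathbb{N}^3$ we write $|w|^\beta=\prod|w_\alpha|^{\beta_\alpha}$.

\begin{prop}\label{flag}
Let $M,\lambda_1,\lambda_2$ be positive integers with $M\ge\lambda_1\ge(e+1)\lambda_2$. Define
\[
(\lambda_\sigma,\omega_\sigma)=
\begin{cases}
(3\lambda_1,\ M)&\text{if }\max\sigma=1,\\
(\lambda_2,\ \lambda_1-e\lambda_2)&\text{if }\max\sigma=2,\\
(1,\ \lambda_2)&\text{if }\max\sigma=3.
\end{cases}
\]
There exist $\cS,\tau_1,\tau_2,\tau_3$ as in $\S\ref{sec4p1}$, with every $\cS_j$ of rank one over $R$, and vectors $w_\alpha\in S_{\{\alpha\}}^{n_\alpha}$, such that for every $\sigma$ the following holds everywhere on $\MM(S_\sigma)$.

$(\mathrm{a})$ For $\alpha\in\sigma$ one has $|m_\alpha(w_\alpha)|\ge|\delta|^{\lambda_\sigma}|w_\alpha|>0$, where $m_\alpha$ is a linear form over $k$ depending only on $\alpha$ and $\sigma$.

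$(\mathrm{b})$ The coefficient of $t^\beta$ in $f(\Psi_\sigma(w))$ has absolute value $\le|\delta|^{\omega_\sigma}|w|^\beta$.
\end{prop}
\begin{proof}
Take $f'$ and $u_1$ from Lemma \ref{approx}, and put $F=f'\circ G$. Since $M\ge\omega_\sigma$, it is enough to prove (b) for $f'$.

We use Bertini's theorem in the following form. On a regular scheme projective over $R$, a general member of a finite dimensional, base point free $k$-linear system is regular and avoids any given finite set of points. This follows from the usual theorem applied to a smooth stratification of the closed fiber.

\emph{Step $1$: a line over a surface.} Let $B$ be the normalized blow-up of the ideal generated by the coordinates of $u_1$. They generate an ample line bundle $I$ on $B$. The closure of the singular locus of $B[1/\delta]$ has dimension $\le1$ and meets the closed fiber in a finite set. Let $U$ be its complement. By resolution of singularities (\cite{Te}) there is a blow-up $B_1\to B$, along an ideal containing a power of $\delta$, which is regular above $U$.

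Let $\ell\in H^0(B,I)$ be a general $k$-linear form in $u_1$, and let $D\subseteq B_1$ be its zero scheme. Then $D$ lies above $U$ and is regular, and none of its components is exceptional over $\Spec R$. Their function fields are thus fraction fields of 2-dimensional quotients of $R$, and they are $C_2$ by Theorem \ref{thmB}. As $F(u_1,0,0)=0$, the condition
\begin{equation}\label{line}
F(t_1u_1,t_2u_2,0)=0
\end{equation}
consists of one equation of each degree $1,\dotsc,e$ in $u_2$. By \eqref{ni} and $\S$\ref{sec2p1} it has a nontrivial solution over every component of $D$. Blowing up closed points, we get a regular surface $D'$ on which $u_2$ is a morphism to $\PP^{n_2-1}$. Let $I'$ be the line bundle generated by $u_2$. The surface $D'$ is the blow-up of $D$ along an ideal $\mathfrak{b}$ of finite colength.

\emph{Step $2$: extending this blow-up to the threefold.} At each point $P$ in the support of $\OO_D/\mathfrak{b}$, regard $\ell$ as a local equation of $D$ and choose an isomorphism $\hat\OO_{B_1,P}\cong\hat\OO_{D,P}[\![\ell]\!]$. Choose $r$ with $\mathfrak{m}_{D,P}^r\subseteq\mathfrak{b}$. Let $B_2\to B_1$ be the blow-up of the ideal of finite colength whose completion at each such $P$ is $(\mathfrak{b},\ell^{r+1})$. The strict transform of $D$ is $D'$.

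Consider a point $\Spec\mathcal{O}_H\to B_2$, where $H$ is a complete valued field with $|\delta|=1/2$. Sections of line bundles, and ideal sheaves, have absolute values at this point, computed with local generators. We claim that
\begin{equation}\label{tube}
|\ell|\le|\delta|^{\lambda_1}\quad\Longrightarrow\quad|\II_{D'}|\le|\delta|^{\lambda_1}.
\end{equation}
This is clear unless the center of the point on $B_1$ is one of the points $P$. In that case $\delta$ lies in the maximal ideal $(\mathfrak{m}_{D,P},\ell)$ and $|\ell|<|\delta|$. Hence $|\mathfrak{m}_{D,P}|\ge|\delta|$. So a generator $g$ of $\mathfrak{b}$ of largest absolute value satisfies $|g|\ge|\delta|^r$, and $|\ell^{r+1}/g|\le|\delta|^{\lambda_1}$. Our point lies in the chart of the blow-up defined by $g$, where $\II_{D'}$ is generated by $\ell$ and $\ell^{r+1}/g$. This proves \eqref{tube}.

The morphism $B_2\to B$ is the blow-up of an ideal containing a power of $\delta$. So there is a very ample line bundle $L=I^h\otimes\mathfrak{c}$ on $B_2$, where $\mathfrak{c}\subseteq\OO_{B_2}$ is an invertible ideal containing $\delta^h$. Replacing $L$ by a power, we may assume that $H^0(B_2,L)\to H^0(D',L)$ is surjective and that $L\otimes I^{-1}\otimes I'^{-1}$ is globally generated on $D'$.

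\emph{Step $3$: a plane over a curve.} Choose general linear forms $m_1,m_2$ over $k$ and a general section $g'$ of $L\otimes I^{-1}\otimes I'^{-1}$ on $D'$. The zero scheme $\Gamma\subseteq D'$ of $m_1(u_1)m_2(u_2)g'$ is regular and finite over $R$. It is thus a disjoint union of spectra of rings $k[\![t]\!]$, whose fraction fields are $C_1$. In view of \eqref{line}, the condition
\begin{equation}\label{plane}
F(t_1u_1,t_2u_2,t_3u_3)=0
\end{equation}
consists of $e-j+1$ equations of degree $j$ in $u_3$, for $j=1,\dotsc,e$. By \eqref{ni} it has a unimodular solution $u_3\in\OO(\Gamma)^{n_3}$.

Lift $m_1(u_1)g'u_2$ to a vector $p\in H^0(B_2,L)^{n_2}$ and put $g_2=m_2(p)$. Then $\Gamma$ is cut out on $D'$ by $g_2$. Choose $g_3\in H^0(B_2,L)$ vanishing nowhere on $\Gamma$. (If $D$ or $\Gamma$ is empty, take any choices with $g_2,g_3\neq0$.) On $B_2[1/\delta]=B[1/\delta]$ we have $L=I^h$, and the sections
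\[
\tau_1=\ell^h,\qquad\tau_2=\delta^{h\lambda_1}g_2,\qquad\tau_3=\delta^{h\lambda_1+\lambda_2}g_3
\]
have no common zero there. Hence $\bigoplus_jH^0(B[1/\delta],L^j)$ is finite over $R[1/\delta][\tau_1,\tau_2,\tau_3]$. Multiplying finitely many homogeneous generators by a large power of $\delta$, we write this ring as $\cS[1/\delta]$ with $\cS$ finite over $R[\tau_1,\tau_2,\tau_3]$. Put
\[
w_1=u_1/\ell,\qquad w_2=p/g_2,
\]
and let $w_3$ be a lift of $u_3$ to the affine open set $\{g_3\ne0\}$ of $B_2$. Each $w_\alpha$ is regular on the part of $B[1/\delta]$ where $\tau_\alpha\ne0$, so it has entries in $S_{\{\alpha\}}$.

\emph{Step $4$: the estimates.} A point of $\MM(S_\sigma)$ gives, by properness, a point $\Spec\mathcal{O}_H\to B_2$ at which $|\tau_\alpha|=\max(|\tau_1|,|\tau_2|,|\tau_3|)$ for all $\alpha\in\sigma$. We measure $u_1$ and $\ell$ in $I$, and $p,g_2,g_3$ and the $\tau_\alpha$ in $L$. Thus $|u_1|=1$ and
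\[
|\ell|^h\le|\tau_1|\le|\ell/\delta|^h.
\]
By \eqref{tube}, if $|\ell|\le|\delta|^{\lambda_1}$ then the center of the point lies on $D'$, and therefore $\max(|g_2|,|g_3|)=1$.

Let $\sigma=\{1\}$. If $|\ell|\le|\delta|^{\lambda_1}$, then $|\tau_1|\ge|\delta|^{h\lambda_1+\lambda_2}$, whence $|\ell|\ge|\delta|^{\lambda_1+\lambda_2+1}$. So $|\ell|\ge|\delta|^{3\lambda_1}$ in any case, which is (a). Statement (b) holds because $F(u_1,0,0)=0$.

If $\sigma$ contains 2 or 3, then $|\ell|^h\le|\tau_1|\le|\delta|^{h\lambda_1}$, so $|\II_{D'}|\le|\delta|^{\lambda_1}$. If $2\in\sigma$, the inequality $|\tau_2|\ge|\tau_3|$ gives moreover
\begin{equation}\label{g2}
1\ge|p|\ge|g_2|\ge|\delta|^{\lambda_2}.
\end{equation}

Let $\max\sigma=2$. Locally $g_2$ lies in the ideal generated by $m_1(u_1)$ and $\II_{D'}$, so $|m_1(u_1)|\ge|\delta|^{\lambda_2}$. With \eqref{g2} this gives (a). By \eqref{line}, the coefficients of $F(t_1u_1,t_2p,0)$ vanish on $D'$, so they have absolute value $\le|\delta|^{\lambda_1}$. With \eqref{g2} this gives (b).

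Let $3\in\sigma$. Then $|g_2|\le|\delta|^{\lambda_2}$, so $|\II_\Gamma|\le|\delta|^{\lambda_2}$ and the center lies on $\Gamma$. Let $\tilde u_2$ be a unimodular lift of $u_2$ near the center. By \eqref{plane}, the coefficients of $F(t_1u_1,t_2\tilde u_2,t_3w_3)$ have absolute value $\le|\delta|^{\lambda_2}$. Modulo $\II_{D'}$, the vector $p$ is a multiple of $\tilde u_2$. So if $2\in\sigma$, \eqref{g2} shows that $\dist(p,\tilde u_2)\le|\delta|^{\lambda_1-\lambda_2}\le|\delta|^{\lambda_2}$. This proves (b). Statement (a) holds for any linear forms whose values on $u_1,u_2,u_3$ vanish nowhere on $\Gamma$.
\end{proof}

\subsection{End of the proof}\label{sec4p4}

\begin{proof}[Proof of Theorem $\ref{thmA}$]
Apply Proposition \ref{flag}, with parameters to be chosen below, and write
\[
G(t_1w_1,t_2w_2,t_3w_3)=\sum_\gamma\Psi_\gamma t^\gamma,\qquad\Psi_\gamma\in S_{\mathrm{supp}\,\gamma}^N.
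\]
We shall correct the $\Psi_\gamma$, one face of the triangle at a time, so as to satisfy the hypotheses of Proposition \ref{triangle}. Say that $\Phi_\gamma$ has \emph{precision} $\omega$ if $|\Phi_\gamma-\Psi_\gamma|\le|\delta|^\omega|w|^\gamma$ on $\MM(S_{\mathrm{supp}\,\gamma})$.

\medskip
\emph{Claim. There is a positive integer $C$, depending only on $f,G,\delta$, with the following property. Let $C\lambda_\sigma<\omega\le\omega_\sigma$. Suppose that the $\Phi_\gamma$ with $\mathrm{supp}\,\gamma\subsetneq\sigma$ are given, that they have precision $\omega$, and that $f(\Phi_{\sigma'})=0$ for all $\sigma'\subsetneq\sigma$. Then one can choose the $\Phi_\gamma$ with support $\sigma$, of precision $\omega-C\lambda_\sigma$, so that $\Phi_\sigma$ is spanning and $f(\Phi_\sigma)=0$.}
\medskip

To prove the claim, put $\lambda=\lambda_\sigma$. The constants implied in $O(\lambda)$ will depend only on $f,G,\delta$. By Proposition \ref{flag} (a) and (T1), the $m_\alpha(w_\alpha)$ are units in $S_\sigma$. Rescaling the variables $t_\alpha$ by units affects neither the hypotheses nor the conclusion. So we may assume that $m_\alpha(w_\alpha)=1$, and then $1\le|w_\alpha|\le|\delta|^{-\lambda}$.

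Let $\Phi'$ have the given coefficients $\Phi_\gamma$ for $\mathrm{supp}\,\gamma\subsetneq\sigma$, and the coefficients $\Psi_\gamma$ for $\mathrm{supp}\,\gamma=\sigma$. All these have size $\le|\delta|^{-O(\lambda)}$. By Proposition \ref{flag} (b), the coefficients of $f(\Phi')$ have size $\le|\delta|^{\omega-O(\lambda)}$. Moreover $f(\Phi')$ is divisible by $t_\sigma=\prod_{\alpha\in\sigma}t_\alpha$, since it vanishes on every proper face. Consider the polynomial map
\[
P(W)=t_\sigma^{-1}f(\Phi'+t_\sigma W),
\]
from $N$-tuples of forms of degree $3-\#\sigma$ to forms of degree $3d-\#\sigma$. Its differential at $0$ is $W\mapsto\sum W_i\,\partial_if(\Phi')$. By \eqref{null}, every monomial of degree $3d-3$ is a combination of the $\partial_if(\Psi_\sigma(w))$ with coefficients of size $\le|\delta|^{-O(\lambda)}$. If $C$ is large, the same is true of $\Phi'$, by a geometric series. Hence $dP_0$ has a right inverse of size $\le|\delta|^{-O(\lambda)}$.

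After scaling source and target by powers $\delta^{O(\lambda)}$, (T1) allows us to apply Lemma \ref{newton}. For $C$ large we obtain a zero $W$ of $P$ of size $\le|\delta|^{\omega-O(\lambda)}$. The tuple $\Phi_\sigma=\Phi'+t_\sigma W$ is still spanning, for the same reason as $\Phi'$. This proves the claim.

Now choose
\[
\lambda_2=3C+1,\qquad\lambda_1=(e+2C+1)\lambda_2,\qquad M=(3C+1)\lambda_1.
\]
Apply the claim first to $\{1\}$, with $\omega=M$. The result has precision $\lambda_1$. Next apply it to $\{2\}$ with $\omega=(2C+1)\lambda_2$, and to $\{1,2\}$ with $\omega=(C+1)\lambda_2$. All coefficients obtained so far have precision $\lambda_2$. Finally apply it to $\{3\}$ with $\omega=3C+1$, to $\{1,3\}$ and $\{2,3\}$ with $\omega=2C+1$, and to $\{1,2,3\}$ with $\omega=C+1$.

Proposition \ref{triangle} now gives a nontrivial zero of $f$ in $\cS_{3q}^N$ for some $q$. As $\cS_{3q}$ is torsion free of rank one over $R$, this is a nontrivial zero over $K$.
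\end{proof}

\begin{remark}\label{remFinal}
Any bound $Cd^3$ for nonsingular forms over $k(\!(x,y,z)\!)$ implies that $k(\!(x,y)\!)$ is $C_2$. Indeed, let $f$ be an anisotropic form of degree $d$ in $N$ variables over $k[\![x,y]\!]$, and let $g$ be a nonsingular form of degree $d$ in $dN$ variables over $k$. Then
\[
f(v_0)+zf(v_1)+\dots+z^{d-1}f(v_{d-1})+z^dg(v_0,\dotsc,v_{d-1})
\]
is nonsingular and anisotropic over $k(\!(x,y,z)\!)$, so $N<Cd^2$. Substituting $f$ into itself repeatedly gives $N^j<Cd^{2j}$ for all $j$, whence $N\le d^2$.
\end{remark}

\begin{question}
The same argument shows that a bound $Cd^4$ for nonsingular forms in dimension 4 would imply the full $C_3$ property in dimension 3. The obstacle in our method is that the varieties produced by Proposition \ref{core} are only known to be rationally connected, whereas section \ref{sec4} needs rational surfaces. Does every hypersurface of degree $d$ in more than $d^3$ variables contain a subvariety, defined over the ground field, which has points over all function fields of threefolds and carries enough rational surfaces to replace Lemma \ref{cubic}?
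\end{question}

\end{document}
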